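\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\e{\mathrm e}
\def\de{\,\mathrm d}
\def\kk{\mathsf k}
\def\bb{\mathsf b}
\def\mm{\mathfrak m}
\def\eps{\varepsilon}
\def\div{\mathop{\rm div}\nolimits}
\def\Im{\mathop{\rm Im}\nolimits}
\def\Re{\mathop{\rm Re}\nolimits}

\begin{document}
\title[Dynamic crack growth along a free path]{Existence and uniqueness for dynamic crack growth along a free path}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove local in time existence and uniqueness for plane elastodynamics coupled with a running crack whose speed and path are both unknown. The tip obeys Griffith's criterion and the principle of local symmetry. The result holds for every homogeneous isotropic material and every positive speed below the Rayleigh speed.
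\end{abstract}
\maketitle

\section{Introduction}
This paper is concerned with predicting where, and how fast, a running crack goes. In the classical theory two conditions are imposed at the tip. Griffith's criterion, in the dynamic form due to Mott, requires the energy release rate $G$ to equal the toughness $G_c$; see \cite{F}. The principle of local symmetry \cite{GS,CR} requires the sliding stress intensity factor $K_{II}$ to vanish; see \cite{AB} for its use in dynamics. If $u$ is the displacement, $X(t)$ is the tip, and $\Gamma_t$ is the crack, this leads to the free boundary problem
\begin{equation}\label{model}
\ddot u=\div\sigma(u)\ \text{ in }\Omega\setminus\Gamma_t,\qquad
\sigma(u)n=0\ \text{ on }\Gamma_t,\qquad
G=G_c,\ \ K_{II}=0\ \text{ at }X(t).
\end{equation}
Its linearization at a straight steady crack is well studied in mechanics \cite{WM,OMW}.

Most of the mathematical literature deals with the first two equations for a prescribed $t\mapsto\Gamma_t$. We refer to \cite{NS,DL,DLu,C} for elastic materials, and to Sapio \cite{S} and Cianci and Dal Maso \cite{CD} for materials with memory. In \cite{S}, which is our starting point, this problem is presented as a preliminary step towards determining the crack. The closest results on the coupled problem are those of Dal Maso, Larsen, and Toader, for a prescribed path in \cite{DLT1} and a free path in \cite{DLT2}; see also Cianci \cite{Ci} for materials with memory. There, bounds on the speed and on higher derivatives of the crack are imposed as constraints, and an evolution is selected by an approximate maximal dissipation condition. This gives neither uniqueness nor an equation for the direction of growth. We know of no existence or uniqueness theorem for \eqref{model} with a free path.

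Our main result, Theorem \ref{main}, provides both. As in \cite{S}, the history up to time $0$ is regarded as known. We show that a smooth history in which the tip runs below the Rayleigh speed has a unique smooth continuation solving \eqref{model} for a short time. There is no constraint on the crack, no regularization, and no smallness or analyticity assumption. We treat purely elastic materials, and we do not address initiation from rest, kinking, or branching.

The difficulty is that energy estimates lose derivatives with respect to $X$, so that a direct iteration fails. We overcome it in three steps. First, we prove that the derivative of the stress intensity factors with respect to $X$ is a first order \emph{differential} operator plus a remainder of lower order (Theorem \ref{thlin}). The reason is that short waves emitted by the tip do not come back to it. Second, we show that the leading coefficient of the linearized tip law is invertible at all sub-Rayleigh speeds (Theorem \ref{thinv}). Third, we use interpolation to turn this gain in a weak norm into a gain in all strong norms. Picard's iteration then converges.

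Several ideas are borrowed. Dilations are a classical tool for detecting outgoing waves \cite{M,MW}, logarithmic weights in hyperbolic estimates appear in \cite{CL}, and nonlinear interpolation goes back to \cite{T}. The factorization in Section \ref{secinv} follows Freund \cite{F}, and the linear problem solved there is the one studied in \cite{WM,OMW}.

Section \ref{secnot} collects the notation and Section \ref{secform} states the problem and the result. Section \ref{secpre} deals with prescribed cracks. The three steps above occupy Sections \ref{seclin}, \ref{secinv}, and \ref{secex}.

\section{Notation}\label{secnot}
The density and the shear modulus are normalized to $1$. The stress is
\[
\sigma(u):=\nabla u+\nabla u^T+(\delta^{-1}-2)(\div u)I,
\]
where $\delta\in(0,1)$ is the squared ratio of the shear speed to the pressure speed. We set
\begin{equation}\label{Q}
a_1:=\sqrt{1-\delta z^2},\qquad a_2:=\sqrt{1-z^2},\qquad
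Q_j(z):=\frac{4a_1a_2-(2-z^2)^2}{z^2a_j}.
\end{equation}
Then $Q_j(0)=2(1-\delta)$, and the first positive zero $c_R\in(0,1)$ of $Q_j$ is the Rayleigh speed. We recall that $Q_j(z)>0$ for $z^2\in(-\infty,c_R^2)$, and that on each half-plane $\R^2_\pm=\{\pm y_2>0\}$
\begin{equation}\label{ray}
\int\sigma(U)\cdot\nabla U\ge c_R^2\int|\partial_1U|^2\qquad\text{for every }U\in H^1(\R^2_\pm;\R^2).
\end{equation}

The slit plane is $\Pi:=\R^2\setminus((-\infty,0]\times\{0\})$. We write $r:=|y|$, $\Pi_\rho:=\Pi\cap\{r<\rho\}$, and $[U](r):=U(-r,0^+)-U(-r,0^-)$. For a function of $(s,y)\in\R\times\Pi$ we put $DU:=(\partial_sU,\nabla U)$, and the index $0$ refers to $s$. The symbol $\|\cdot\|$ denotes an $L^2$ norm, $C^\alpha$ is a H\"older space, and $\perp$ is the counterclockwise rotation by $\pi/2$. Smooth means $C^\infty$.

\section{Formulation of the coupled problem, main result}\label{secform}
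Let $\Omega\subset\R^2$ be a bounded Lipschitz domain, whose boundary is divided into $\partial_D\Omega$ and $\partial_N\Omega$. Let $a<0\le T$, and let $\Gamma_a\subset\overline\Omega$ be a closed null set. A \emph{tip motion} on $[a,T]$ is a smooth injective map $X\colon[a,T]\to\Omega$ with $X(a)\in\Gamma_a$, $X(t)\notin\Gamma_a$ for $t>a$, and $0<|\dot X|<c_R$. The crack at time $t$ is $\Gamma_t:=\Gamma_a\cup X([a,t])$, and $n:=\dot X^\perp/|\dot X|$. We assume:
\begin{itemize}
\item[(E)] Korn's inequality and the trace inequality on $\partial\Omega$ hold in $H^1(\Omega\setminus\Gamma_0;\R^2)$;
\item[(D)] the data satisfy $u_D\in H^2_{loc}(\R;L^2(\Omega))\cap H^1_{loc}(\R;H^1(\Omega\setminus\Gamma_a))$ and $N\in H^1_{loc}(\R;L^2(\partial_N\Omega))$.
\end{itemize}
Condition (E) follows from the geometric hypotheses of \cite{S}. By localization it extends to $\Gamma_t$ for $t>0$. Let $V^D_t$ be the space of functions in $H^1(\Omega\setminus\Gamma_t;\R^2)$ vanishing on $\partial_D\Omega$.

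\begin{definition}
A \emph{weak solution} for the tip motion $X$ is a function $u\in L^\infty(a,T;H^1(\Omega\setminus\Gamma_T))$ such that $\dot u\in L^\infty(a,T;L^2(\Omega))$, $u(t)-u_D(t)\in V_t^D$ for a.e.\ $t$, and
\[
\int_a^T\!\!\int_\Omega\big(\sigma(u)\cdot\nabla\varphi-\dot u\cdot\dot\varphi\big)=\int_a^T\!\!\int_{\partial_N\Omega}N\cdot\varphi
\]
for every $\varphi\in L^2(a,T;V_T^D)\cap H^1_0(a,T;L^2(\Omega))$ with $\varphi(t)\in V^D_t$ for a.e.\ $t$.

We call $u$ \emph{regular} on a closed interval $I$ if, for $t\in I$ and $x\ne X(t)$ within a fixed distance of $X(t)$, it is smooth up to each face of the crack and
\begin{equation}\label{reg}
|\nabla^i(\partial_t+\dot X\cdot\nabla)^ju|\le C_{ij}\big(1+|x-X(t)|^{\frac12-i}\big)\qquad\text{for every }i,j\ge0 .
\end{equation}
\end{definition}

Let $[u]$ be the jump of $u$ across the crack, oriented by $n$. For a regular solution the limit
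\[
k(t):=\lim_{t'\to t^-}\frac{[u](t,X(t'))}{|X(t)-X(t')|^{1/2}}
\]
exists (see Lemma \ref{lemexp}). Its normal and tangential components $k_n$, $k_\tau$ determine the stress intensity factors and the energy release rate through the classical formulas \cite[Sections 4.3 and 5.3]{F}
\[
K_I=\tfrac{\sqrt{2\pi}}4Q_1k_n,\qquad K_{II}=\tfrac{\sqrt{2\pi}}4Q_2k_\tau,\qquad G=\tfrac\pi{16}\big(Q_1k_n^2+Q_2k_\tau^2\big),
\]
where $Q_j=Q_j(|\dot X|)$. We fix the toughness $G_c>0$.

\begin{definition}
A tip motion $X$ and a weak solution $u$ form a \emph{Griffith evolution} on $I$ if $u$ is regular on $I$ and $G=G_c$, $K_{II}=0$, $K_I>0$ on $I$. These three conditions are equivalent to
\begin{equation}\label{law}
k(t)=\kappa(|\dot X(t)|)\,n(t),\qquad \kappa:=4\sqrt{G_c/(\pi Q_1)} .
\end{equation}
\end{definition}

Since the energy flux into the tip is $G|\dot X|$, the condition $G=G_c$ expresses the energy-dissipation balance of \cite{DLT1,DLT2}.

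\begin{theorem}\label{main}
Let $X$ be a tip motion and $u$ a weak solution on $[a,0]$, which form a Griffith evolution on $[-t_0,0]$ for some $t_0>0$. Then there exist $T>0$ and an extension of $(X,u)$ to $[a,T]$ which is a Griffith evolution on $[-t_0,T]$. Any two such extensions coincide on their common interval of definition.
\end{theorem}

\begin{remark}
A simple admissible history is the steady opening field of the crack $X(t)=vte_1$, with intensity $\kappa(v)$, plus a shear wave $f(t+x_1)e_2$. Here $f$ is any smooth function vanishing on $(-\infty,0]$. The wave meets the tip at time $0$ and loads it in the sliding mode. The theorem determines the subsequent path.
\end{remark}

The proof is completed in Section \ref{secex}. After a rigid motion we assume $X(0)=0$ and $\dot X(0)=ve_1$, with $0<v<c_R$.

\section{The problem with a prescribed crack}\label{secpre}
\subsection{Hyperbolic systems in the slit plane}
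Write $\mathbb G\,Du\cdot D\varphi:=\sigma(u)\cdot\nabla\varphi-\dot u\cdot\dot\varphi$. A change of variables $(t,x)=\Phi(s,y)$ replaces $\mathbb G$ by $\mathsf A(D\Phi)$, where
\[
\mathsf A(P)\,\Xi\cdot\Xi':=|\det P|\;\mathbb G(\Xi P^{-1})\cdot(\Xi'P^{-1}).
\]
Let $\Phi_0(s,y):=(s/v,s+y_1,y_2)$ and $A_0:=\mathsf A(D\Phi_0)$, so that
\[
vA_0DU\cdot DW=\sigma(U)\cdot\nabla W-v^2(\partial_s-\partial_1)U\cdot(\partial_s-\partial_1)W .
\]
We study the problem
\begin{equation}\label{sys}
\iint (A\,DU-F)\cdot DW=0\qquad\text{for every $W\in H^1(\R\times\Pi)$ with bounded support.}
\end{equation}
Throughout, $A$ is symmetric, all $\partial_s^jA$ are bounded, and $\|A-A_0\|_\infty$ is small. By \eqref{ray} and Korn's inequality on the half-planes, the energy
\[
\mathcal E:=\frac12\int_\Pi\Big(\sum_{i,j=1}^2A^{ij}\partial_jU\cdot\partial_iU-A^{00}\partial_sU\cdot\partial_sU\Big)
\]
is then comparable with $\|DU(s)\|^2$. A function is called \emph{causal} if it vanishes for $s$ near $-\infty$.

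\begin{lemma}\label{lemhyp}
\emph{(i)} For every causal $F\in C^\infty(\R;L^2(\Pi))$, problem \eqref{sys} has a unique causal solution $U\in C^\infty(\R;H^1(\Pi))$. If $F=0$ before the bounded interval $I$, then
\begin{equation}\label{en}
\sup_I\|\partial_s^jDU\|\le C_j\int_I\Big(\|\partial_s^{j+1}F\|+\sum_{i=2}^{j+1}\|\partial_s^iA\|_\infty\|\partial_s^{j+1-i}DU\|\Big)\de s,
\end{equation}
where $C_j$ depends on $A$ and $I$ only through a bound on $\int_I\|\partial_sA\|_\infty\de s$.

\emph{(ii)} Supports propagate with speed at most $c=c(v,\delta)$. Moreover, suppose that an open set contains the backward cone $\{|y-y_0|\le c(s_0-s)\}$ of each of its points. Then every causal $H^1_{loc}$ solution with $F=0$ in that set is zero.

\emph{(iii)} If $\beta$ is large in terms of $\|\partial_sA\|_\infty$, every solution with $\e^{-\beta s}DU\in H^1(\R;L^2)$ and $\e^{-\beta s}U\in L^2$ satisfies
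\begin{equation}\label{wen}
\beta\|\e^{-\beta s}DU\|\le C\|(\beta+|\partial_s|)\e^{-\beta s}F\|,
\end{equation}
with norms in $L^2(\R\times\Pi)$.
\end{lemma}
\begin{proof}
Testing with $\partial_sU$ gives
\[
\frac{\mathrm d}{\mathrm ds}\Big(\mathcal E-\sum_{i=1}^2\int F^i\cdot\partial_iU\Big)=\int\Big(\frac12\partial_sA\,DU-\partial_sF\Big)\cdot DU .
\]
This identity and its versions for $\partial_s^jU$ hold for Galerkin approximations. Gronwall's lemma then gives existence and \eqref{en}. Uniqueness follows by testing with solutions of the backward problem.

For (ii), use $s+\min\{|y-y_0|,L\}/c$ as the time variable, with $L$ arbitrary. For $c$ large the new coefficients are still close to $A_0$, so (i) gives the bound on the speed. The second assertion follows by testing with backward solutions, whose supports are now controlled.

For (iii), test with $\e^{-2\beta s}\partial_sU$. The term containing $A$ equals $\int\e^{-2\beta s}(2\beta+O(1))\mathcal E\de s$. The other term is at most $C\|(\beta+|\partial_s|)\e^{-\beta s}F\|\,\|\e^{-\beta s}DU\|$.
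\end{proof}

We need the following facts on elliptic problems near a tip \cite{K,KMR,CoD}. Let $A$ be constant and let $\mathsf a$ be its spatial bilinear form. The only singular exponent of the Neumann problem in $\Pi$ with real part in $(0,1)$ is $\frac12$, without logarithms. The corresponding solutions are $S_A\kk$, $\kk\in\R^2$, where the matrix $S_A(y)$ is homogeneous of degree $\frac12$, is smooth in $A$, and satisfies $[S_A]=\sqrt r\,I$. (By the symmetry $y\mapsto-y$, the jump-to-traction map is a constant definite matrix times $|\partial_1|$, so the exponents are those of the Laplacian.)

Kondratiev's theorem then reads as follows. Let $U\in H^1(\Pi_1)$ satisfy $\mathsf a(U,W)=\int(f_1\cdot\nabla W+f_0\cdot W)$ for all $W$ vanishing near $r=1$, with $r^{-3/4}f_1,f_0\in L^2$. Then $U=S_A\kk+U^\flat$, and $(\kk,r^{-3/4}\nabla U^\flat)\in\R^2\times L^2(\Pi_{1/2})$ is the image of $(\nabla U,r^{-3/4}f_1,f_0)$ under a bounded linear operator which depends smoothly on $A$.

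\begin{lemma}\label{lemexp}
Let $A$ be smooth and let $U$ solve \eqref{sys} in $I\times\Pi_1$ with $F=0$ and $DU\in C^\infty(I;L^2)$. Then $U(s)=S_{A(s,0)}\kk(s)+U^\flat(s)$, where
\begin{equation}\label{E}
\big(\kk(s),r^{-3/4}\nabla U^\flat(s)\big)=\mathsf E\big(A(s),\partial_sA(s)\big)\big(DU(s),\partial_sDU(s)\big).
\end{equation}
Here $\mathsf E$ is a bounded linear operator from $L^2\times L^2$ to $\R^2\times L^2(\Pi_{1/2})$. It depends smoothly on its argument in $C^1\times C^0$, with derivatives bounded on bounded sets. Moreover, locally uniformly,
\begin{equation}\label{con}
|\nabla^i\partial_s^jU|\le C_{ij}(1+r^{\frac12-i}),\qquad [U](s,r)=\kk(s)\sqrt r+o(\sqrt r).
\end{equation}
For $i+j\ge1$, the constant $C_{ij}$ depends only on finitely many derivatives of $A$ and norms $\|\partial_s^lDU\|$.
\end{lemma}
\begin{proof}
Formula \eqref{E} is Kondratiev's theorem for $A(s,0)$, with
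\[
f_1^i=\sum_{j=1}^2\big(A^{ij}(s,0)-A^{ij}\big)\partial_jU-A^{i0}\partial_sU,\qquad f_0=\partial_s(A\,DU)^0 .
\]
Indeed $|A(s,0)-A|\le Cr$, and $\|r^{-3/4}\partial_sU\|\le C\|\partial_sU\|_{H^1}$ by Sobolev's inequality.

Differentiating \eqref{E} in $s$ gives $\|\nabla\partial_s^jU\|_{L^2(\Pi_\rho)}\le C_j\sqrt\rho$. Hence the averages of $\partial_s^jU$ over dyadic slit annuli are bounded. Rescale these annuli to unit size and apply the regularity estimates for the coercive Neumann problem. Induction on $i$, and for fixed $i$ on $j$, gives the first part of \eqref{con}. The trace inequality on the same annuli gives
\begin{equation}\label{tr}
\int_0^{1/4}r^{-5/2}|[U^\flat]|^2\de r\le C\|r^{-3/4}\nabla U^\flat\|^2.
\end{equation}
Together with $|\partial_r[U^\flat]|\le Cr^{-1/2}$, this proves the second part.
\end{proof}

By scaling, the lemma holds on $\Pi_\rho$ for every $\rho$. Notice that bounds of the form \eqref{reg} are invariant under smooth changes of the variables $(t,x)$. Indeed, a vector field tangent to the curve described by the tip is a multiple of $\partial_t+\dot X\cdot\nabla$ plus a spatial field vanishing on that curve.

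\subsection{Dependence on the crack}
We describe a tip motion near $t=0$ by a function $\gamma=(\gamma_0,\gamma_2)$: the tip reaches the point $(\xi,\gamma_2(\xi))$ at the time $\tau(\xi):=\xi/v+\gamma_0(\xi)$. We identify $\gamma$ with $(\gamma_0,0,\gamma_2)\in\R^3$. If $\gamma'$ is small, the map
\[
\Phi_\gamma(s,y):=\Phi_0(s,y)+\gamma(s+y_1)
\]
is a diffeomorphism sending the slit $\{y_1\le0,\,y_2=0\}$ onto the crack in space-time. A \emph{chart} for $\gamma$ is a smooth map $\Psi$ which agrees with $\Phi_\gamma$ on the slit, such that $D\Psi$ is uniformly close to $D\Phi_0$ and has bounded derivatives.

By \eqref{con}, the coefficient $\kk$ of $u\circ\Psi$ does not depend on the chart, and $\kk(s)=(|\dot X|/v)^{1/2}k(\tau(s))$. Thus \eqref{law} becomes
\begin{equation}\label{law2}
\kk=\bb(\gamma'),\qquad \bb(p):=\sqrt{|V|/v}\;\kappa(|V|)\frac{V^\perp}{|V|},\qquad V:=\frac{(1,p_2)}{1/v+p_0}.
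\end{equation}
The equation and \eqref{law} are invariant under the dilation $u\mapsto\rho^{-1/2}u(\rho t,\rho x)$, which replaces $\gamma'$ by $\gamma'(\rho\,\cdot)$ and $\kk$ by $\kk(\rho\,\cdot)$.

We fix, in this order, a large integer $m$, a small $\eps_0>0$, and a large radius $\rho_0$, depending only on $v$ and $\delta$.

\begin{lemma}\label{lemref}
After a dilation, there exist a smooth $\bar\gamma$ with $\|\bar\gamma'\|_{C^m(\R)}\le\eps_0$ and a regular solution $\bar u$ for this crack in $\{|t|,|x|<\rho_0\}$, which agree there with the given history for $t\le0$. The coefficient $\bar\kk$ of $\bar u$ can be taken arbitrarily close to $\bb(0)$ on $[-1,1]$.
\end{lemma}
\begin{proof}
Extend $X$ smoothly. Since $\gamma'(0)=0$, a dilation and a cutoff of $\gamma'$ far from the origin give $\bar\gamma$. Use the coordinates $(t,x)=(\bar\tau(s),s+y_1,y_2+\bar\gamma_2(s+y_1))$. In them the history is a smooth function of $s\le0$ with values in $H^1$ of a large slit disc. Extend it by Borel's lemma.

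The residual of the equation, multiplied by a cutoff in $y$, is smooth with values in $H^1(\Pi)'$ and vanishes for $s\le0$. By Riesz' theorem and an integration in $s$, it is represented by a source $F$ as in \eqref{sys}, vanishing for $s\le0$. Subtract the corresponding causal solution and apply Lemma \ref{lemexp}. A further dilation gives the last assertion.
\end{proof}

Let $\vartheta$ be smooth, with $\vartheta=1$ on $(-\infty,1]$ and $\vartheta=0$ on $[2,\infty)$, and set $\chi(y):=\vartheta(y_1)\vartheta(|y_2|)$. Let $h\colon\R\to\R^2$ be smooth with bounded derivatives, small in $C^1$, and zero on $(-\infty,-2]$. Then
\[
\Psi_h:=\Phi_{\bar\gamma}+\chi(y)h(s+y_1)
\]
is a chart for $\bar\gamma+h$. Put $A_h:=\mathsf A(D\Psi_h)$, $\bar A:=\mathsf A(D\Phi_{\bar\gamma})$, and $\bar U:=\bar u\circ\Phi_{\bar\gamma}$. For $s<10$ we define $U_h-\bar U$ as the causal solution with coefficient $A_h$ and source $(\bar A-A_h)D\bar U$. If $\rho_0$ is large, its support lies well inside the domain of $\bar U$. Thus $u_h:=U_h\circ\Psi_h^{-1}$ is a regular solution for the crack $\bar\gamma+h$. We denote its coefficient by $\kk[h]$.

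Lemma \ref{lemhyp}(ii) has two consequences.
\begin{itemize}
\item \emph{Covariance.} The same $u_h$ and $\kk[h]$ are obtained from any chart for $\bar\gamma+h$ which equals $\Phi_{\bar\gamma}$ outside $\{s+y_1\ge-2,\ y_1\le2,\ |y_2|\le2\}$.
\item \emph{Causality.} The value $\kk[h](s)$ depends only on $h|_{(-\infty,s]}$. Indeed, for $\eps_0$ small the sets $\{t<\tau(s)\}$ contain the backward cones of their points.
\end{itemize}
Let $\mathcal H$ be the convex set of those $h$ which vanish on $(-\infty,0]$ and satisfy $\|h\|_{C^m}<\eps_1$, where $\eps_1\le\eps_0$ is small. From now on constants may depend on $\bar u$, but not on $h\in\mathcal H$. We shall need uniformity in $h$ for only finitely many of the bounds \eqref{con}, and $m$ is chosen large enough to ensure it.

\begin{lemma}\label{lemdep}
\emph{(i)} Let $h\in\mathcal H$, $\lambda\ge1$, and $\|h\|_{C^{m+j}}\le L_j\lambda^j$ for every $j$. Then $\|\kk[h]\|_{C^j([-1,1])}\le C_j\lambda^j$, where $C_j$ depends on the $L_i$ but not on $\lambda$.

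\emph{(ii)} For $h\in\mathcal H$ and $g\in C_c^\infty(-2,4)$, the function $\kk[h+\eps g](s)$ is smooth in $(\eps,s)$ for small $\eps$. Its derivative $\mathcal T_hg$ at $\eps=0$ is linear in $g$, and $|\mathcal T_hg|\le C\|g\|_{C^3}$ on $[0,1]$.
\end{lemma}
\begin{proof}
In (i) we have $\|A_h\|_{C^{j+2}}\le C_j\lambda^j$. Induction in \eqref{en} gives $\|\partial_s^{j+1}DU_h\|\le C_j\lambda^j$, and we conclude by \eqref{E}.

For (ii), apply \eqref{en} to difference quotients in $\eps$. The derivative $U'$ of $U_{h+\eps g}$ is the causal solution with source $-A'DU_h$, where $A'$ is the derivative of $A_{h+\eps g}$. Higher derivatives are treated in the same way. It remains to differentiate \eqref{E}.
\end{proof}

\section{Linearization with respect to the crack}\label{seclin}
The bound in Lemma \ref{lemdep}(ii) is far too weak to solve \eqref{law2}. The aim of this section is the following improvement.

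\begin{theorem}\label{thlin}
There exists a smooth matrix-valued function $\mathsf C(p,\kk)$, linear in $\kk$, such that for every $h\in\mathcal H$ and $g\in C^\infty_c(-1,3)$
\[
\mathcal T_hg=\mathsf C(\bar\gamma'+h',\kk[h])\,g'+\mathcal R_hg,\qquad \sup_{[0,1]}|\mathcal R_hg|\le C\|g\|_{C^{19/20}} .
\]
\end{theorem}

We begin with steady cracks. Let $p$ be small, $\gamma(\xi)=p\xi$, and $A_*:=\mathsf A(D\Phi_\gamma)$. Then $U_*:=S_{A_*}\kk$ is a solution in all of $\R\times\Pi$. The construction of the previous section, with $U_*$ in place of $\bar U$, defines a linearized operator $\mathcal T_*$ on $C_c^\infty(\R)$.

\begin{lemma}\label{lemst}
We have $\mathcal T_*g=\mathsf C(p,\kk)g'$, with $\mathsf C$ smooth, and linear in $\kk$.
\end{lemma}
\begin{proof}
The operator is continuous and commutes with translations, so it is the convolution with a distribution. By causality this distribution is supported in $[0,\infty)$. Since $U_*$ is invariant under dilations, covariance gives $\mathcal T_*(\rho g(\cdot/\rho))=(\mathcal T_*g)(\cdot/\rho)$. Hence the distribution is homogeneous of degree $-2$.

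Such distributions are combinations of the finite part of $s^{-2}$ and the derivative of the Dirac mass \cite[Section 3.2]{H}. The support excludes the former. Smoothness in $p$ follows by evaluating on a fixed $g$ and arguing as in Lemma \ref{lemdep}.
\end{proof}

The next lemma says that a wave of length $\hbar$, produced at the origin and along the trajectory $s+y_1=0$ of a material point, is not felt by the tip at time $1$. We put $Z:=s\partial_s+y\cdot\nabla$.

\begin{lemma}\label{lemret}
Let $A-A_0$ be supported in a fixed bounded set and sufficiently small in $C^{60}$, and let $\hbar>0$ be small. Let $F,F_0,\dots,F_{26}$ be supported in $\{-3\hbar\le s\le3,\ |s+y_1|\le\hbar\}$, with
\begin{equation}\label{src}
\|\partial_s^jZ^iF\|\le\hbar^{-1-j}\quad(j\le5,\ i\le27),\qquad
F=\hbar^{25}\sum_{j=0}^{26}\partial_s^jF_j,\qquad\|F_j\|\le1 .
\end{equation}
Then the causal solution of \eqref{sys} satisfies
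\[
\|DU(1)\|_{L^2(\Pi_{r_1})}+\|\partial_sDU(1)\|_{L^2(\Pi_{r_1})}\le C\hbar,
\]
where $r_1>0$ and $C$ are independent of $A$, $F$, and $\hbar$.
\end{lemma}
\begin{proof}
We introduce the dilation parameter as a new variable. Let
\[
\mathcal U(s,\theta,y):=\vartheta(|\theta|)U(\e^\theta s,\e^\theta y),\qquad
\mathcal F(s,\theta,y):=\vartheta(|\theta|)\e^\theta F(\e^\theta s,\e^\theta y).
\]
For each $\theta$ they satisfy \eqref{sys} with the coefficient $\mathcal A:=A_0+\vartheta(|\theta|/2)(A-A_0)(\e^\theta s,\e^\theta y)$. In this proof norms are taken in $(s,\theta,y)$, and $\eta=(\omega,\nu)$ is the Fourier variable dual to $(s,\theta)$.

\emph{Step 1: a weighted estimate.} Consider the sets
\[
\mathcal O_1:=\{|\omega|\ge2\hbar^{-1/2},\ |\nu|\le|\omega|/16\}\subset
\mathcal O_2:=\{|\omega|\ge\hbar^{-1/2},\ |\nu|\le|\omega|/8\}.
\]
Choose an even function $\phi\colon\R^2\to[0,1]$ with $\phi=0$ on $\mathcal O_1$, $\phi=1$ outside $\mathcal O_2$, and $|\nabla\phi|\le C/(|\omega|+\hbar^{-1/2})$. Set
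\[
\beta:=\log(1/\hbar),\qquad \mm(\eta):=\hbar^{-13\phi(\eta)},
\]
and denote by $\mm$ also the Fourier multiplier. We have $(|\omega|+\hbar^{-1/2})|\phi(\eta)-\phi(\eta')|\le C|\eta-\eta'|$ for all $\eta,\eta'$. The ratio $\mm(\eta)/\mm(\eta')$ is therefore bounded if $|\eta-\eta'|\le\hbar^{-1/4}$. Otherwise it is at most $\hbar^{-13}\le|\eta-\eta'|^{52}$. Hence
\begin{equation}\label{ratio}
\frac{\mm(\eta)}{\mm(\eta')}\le C(1+|\eta-\eta'|)^{52},\qquad
(\beta+|\omega|)\Big|\frac{\mm(\eta)}{\mm(\eta')}-1\Big|\le C\beta(1+|\eta-\eta'|)^{53}.
\end{equation}
Let $\mathcal W:=\e^{-\beta s}D\mathcal U$. Since $\mathcal A-A_0$ has compact support in $(s,\theta)$, Young's inequality and \eqref{ratio} give
\[
\|(\beta+|\partial_s|)[\mathcal A,\mm]\mathcal W\|\le C\beta\|A-A_0\|_{C^{60}}\|\mm\mathcal W\| .
\]
The function $\e^{\beta s}\mm(\e^{-\beta s}\mathcal U)$ solves \eqref{sys} with source $\e^{\beta s}\big(\mm(\e^{-\beta s}\mathcal F)+[\mathcal A,\mm]\mathcal W\big)$. We apply \eqref{wen} and integrate in $\theta$. All norms are finite because $\mm$ is bounded, so the commutator can be absorbed:
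\[
\|\mm\mathcal W\|\le C\|(\beta+|\partial_s|)\,\mm(\e^{-\beta s}\mathcal F)\| .
\]
On the support of $\mathcal F$ we have $\e^{-\beta s}\le C$, and $\partial_\theta$ acts as $Z$ up to bounded terms. We estimate the right-hand side by \eqref{src} in three regions.
\begin{itemize}
\item On $\mathcal O_1$ we have $\mm=1$, and the contribution is at most $C\hbar^{-2}$.
\item On $\{|\omega|\le2\hbar^{-1/2}\}$, the representation of $F$ gives $C\hbar^{-1/2}\hbar^{-13}\hbar^{25}\hbar^{-13}=C\hbar^{-3/2}$.
\item Elsewhere $(\beta+|\omega|)\mm\le C|\nu|^{27}$, and the contribution is at most $C\hbar^{-1}$.
\end{itemize}
Thus $\|\mm\mathcal W\|\le C\hbar^{-2}$. The same bound holds with $\mathcal W$ replaced by $\e^{-\beta s}\mathcal U=(\partial_s+\beta)^{-1}(\e^{-\beta s}\partial_s\mathcal U)$.

\emph{Step 2: ellipticity near the tip.} Let $\psi,\tilde\psi$ be smooth cutoffs supported in $\{|s-1|<\frac14,\ |\theta|<\frac14,\ |y|<r_0\}$, with $\tilde\psi=1$ on the support of $\psi$. Let $V:=\psi\,\mathcal U$. All derivatives of $\psi\e^{\beta s}$ are $O(\hbar^{-2})$, and $\partial_\theta\mathcal U=Z\mathcal U$ in this region. Step 1 and the first inequality in \eqref{ratio} therefore give $\|\mm V\|+\|\mm\partial_\theta V\|\le C\hbar^{-4}$. Splitting the frequencies into $\mathcal O_2$ and its complement, we obtain
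\begin{equation}\label{micro}
\|V\|\le\hbar^{1/2}\|\partial_sV\|+C\hbar^9,\qquad
\|\partial_\theta V\|\le\tfrac18\|\partial_sV\|+C\hbar^9 .
\end{equation}
For $r_0$ and $\hbar$ small, $\mathcal F=0$ in this region. Testing the equation with $\psi^2\mathcal U$ and using the coerciveness of the spatial form, we get
\[
\|\nabla V\|\le C_0\|\partial_sV\|+C\|\tilde\psi\,\mathcal U\|,
\]
where $C_0$ depends only on $v$ and $\delta$. The identity $s\partial_s\mathcal U=\partial_\theta\mathcal U-y\cdot\nabla\mathcal U$ gives
\[
\tfrac34\|\partial_sV\|\le\|\partial_\theta V\|+r_0\|\nabla V\|+C\|\tilde\psi\,\mathcal U\| .
\]
Fix $r_0$ with $r_0C_0\le\frac18$. These two inequalities and \eqref{micro} yield
\[
\|DV\|\le C\|\tilde\psi\,\mathcal U\|+C\hbar^9,\qquad
\|\psi\,\mathcal U\|\le C\hbar^{1/2}\|\tilde\psi\,\mathcal U\|+C\hbar^9 .
\]
We iterate with finitely many nested cutoffs, starting from the bound $C\hbar^{-4}$. It follows that $\|DU\|\le C\hbar^9$ in $L^2$ of a fixed neighborhood of $(s,y)=(1,0)$. By \eqref{en} we also have $\|\partial_s^jDU\|\le C\hbar^{-6}$ there, for $j\le4$. By interpolation, $DU$ is $O(\hbar^{3/2})$ in $H^2$ with respect to $s$, with values in $L^2$. Sobolev's embedding concludes the proof.
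\end{proof}

\begin{proof}[Proof of Theorem \ref{thlin}]
We define $\mathcal R_h$ by the formula in the statement, with $\mathsf C$ given by Lemma \ref{lemst}. We first consider a wave packet
\begin{equation}\label{packet}
g(\xi)=f^{(26)}\big((\xi-s_0)/\mu\big),
\end{equation}
supported in $(-2,4)$, where $f$ lies in a bounded subset of $C_c^\infty(-1,1)$ and $\mu\le\mu_0$, with $\mu_0$ small. By causality $\mathcal R_hg=0$ for $s<s_0-\mu$. We claim that, for $s\le1$,
\begin{equation}\label{claim}
|\mathcal R_hg(s)|\le
\begin{cases}
C\mu^{-7/8}&\text{if }|s-s_0|\le\mu^{15/16},\\
C\mu(s-s_0)^{-2}&\text{if }s-s_0\ge\mu^{15/16}.
\end{cases}
\end{equation}

By covariance we may compute $\mathcal T_hg$ with the charts $\Psi_h+\eps\chi(y/\mu)g(s+y_1)$. Given $d>0$, we set $\hbar:=\mu/d$ and
\begin{gather*}
A(s,y):=A_h(s_0+ds,dy),\qquad U(s,y):=d^{-1/2}U_h(s_0+ds,dy),\\
Y:=\chi(y/\hbar)f^{(26)}\big((s+y_1)/\hbar\big),\qquad A':=D\mathsf A\big(D\Psi_h(s_0+ds,dy)\big)[DY].
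\end{gather*}
Let $U'$ be the causal solution with coefficient $A$ and source $F:=-A'DU$. Then $d\,\mathcal T_hg(s_0+ds)$ is the first component of the derivative of the right-hand side of \eqref{E} at $(A,U)$ in the direction $(A',U')$.

\emph{Step 1: short delays.} Take $d=\mu$ and $L:=\mu^{-1/16}$. Let $A_*,U_*,A_*',U_*'$ be the corresponding objects for the steady crack with $p=(\bar\gamma'+h')(s_0)$ and $\kk=\kk[h](s_0)$. For $s\le L$, both $U'$ and $U_*'$ are supported in $\{|s|,|y|\le CL\}$. On this set $A-A_*$ and $A'-A'_*$ are $O(\mu L)$ in $C^4$, and $\partial_s^iA=O(\mu)$ for $1\le i\le4$. By Lemma \ref{lemexp}, for $j\le2$,
\[
\|\partial_s^j(DU-DU_*)(s)\|_{L^2(\Pi_{CL})}\le C\big(\mu^{1/4}L^{3/4}+\mu L^{3/2}+\mu^{1/2}L\big)\le C\mu^{1/4}L .
\]
The three terms come from $U^\flat$, from the variation of $(p,\kk)$, and from the derivatives in $s$.

For each $s$ the support of $A_*'$ has bounded measure, so \eqref{en} gives $\|\partial_s^jDU_*'\|\le CL$ for $j\le3$. The difference $U'-U'_*$ solves \eqref{sys} with the source
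\[
A_*'DU_*-A'DU-(A-A_*)DU_*',
\]
which is $O(\mu^{1/4}L)$ in $L^2(\Pi)$ together with two derivatives in $s$. Hence $\|\partial_s^jD(U'-U_*')\|\le C\mu^{1/4}L^2=C\mu^{1/8}$ for $j\le1$. By \eqref{E} and Lemma \ref{lemst},
\[
|\mathcal T_hg(s)-\mathsf C(p,\kk)g'(s)|\le C\mu^{-7/8}\qquad\text{for }|s-s_0|\le\mu^{15/16}.
\]
Evaluating $\mathsf C$ at $s$ rather than at $s_0$ produces a bounded error. This proves the first case of \eqref{claim}.

\emph{Step 2: long delays.} Take $d=s-s_0\in[\mu^{15/16},3]$, so that $\hbar\le\mu_0^{1/16}$. By Lemma \ref{lemhyp}(ii) we do not change $U'$ before time $2$ if we cut off $F$ between the times $2$ and $3$, and $A-A_0$ outside a fixed bounded set. We then have $\|A-A_0\|_{C^{60}}\le C\eps_0$.

The source $F$ is a finite sum of terms
\[
\hbar^{-1}\tilde\chi(y/\hbar)\,\tilde f^{(26)}\big((s+y_1)/\hbar\big)\,B(s,y).
\]
Here $\tilde\chi$ is $\chi$ or a first derivative of $\chi$, and $\tilde f$ is a component of $f$ or $f'$. By \eqref{con}, the functions $\partial_s^jZ^iB$ with $i,j\le27$ are bounded in $L^2$ of a fixed bounded set containing the support of $F$, uniformly in $d$. Powers of $Z$ applied to the factors $\tilde\chi$ and $\tilde f^{(26)}$ produce no negative powers of $\hbar$. Moreover $\tilde f^{(26)}((s+y_1)/\hbar)=\hbar^{26}\partial_s^{26}[\tilde f((s+y_1)/\hbar)]$. By Leibniz' rule a fixed multiple of $F$ satisfies \eqref{src}.

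Since $A'=0$ near $(1,0)$, Lemma \ref{lemret} and \eqref{E} on a small disc give $d\,|\mathcal T_hg(s)|\le C\hbar$. As $g'(s)=0$, this is the second case of \eqref{claim}.

\emph{Step 3: summation.} Let $\varphi\in C_c^\infty(-1,1)$ have integral $1$ and vanishing moments of orders $1,\dots,26$, and put $\varphi_\mu:=\mu^{-1}\varphi(\cdot/\mu)$. Then $\varphi_{1/2}-\varphi=\tilde\varphi^{(26)}$, with $\tilde\varphi\in C_c^\infty(-1,1)$ of mean zero. For a general $g$ we have, with convergence in $C^3$,
\[
g=\varphi_{\mu_0}*g+\sum_{\mu=2^{-l}\mu_0,\ l\ge0}\mu^{26}(\tilde\varphi_\mu*g)^{(26)},\qquad
|(\tilde\varphi_\mu*g)^{(j)}|\le C_j\mu^{\frac{19}{20}-j}\|g\|_{C^{19/20}}.
\]
The first term is handled by Lemma \ref{lemdep}(ii). In the others, split $\tilde\varphi_\mu*g$ by a partition of unity at scale $\mu$. Each term becomes $\mu^{19/20}\|g\|_{C^{19/20}}$ times a sum of packets \eqref{packet}, with $s_0\in\mu\mathbb Z$. The sum of \eqref{claim} over these $s_0$ is at most $C\mu^{-15/16}$. Since $\frac{19}{20}>\frac{15}{16}$, the sum over $\mu$ converges.
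\end{proof}

\section{Invertibility of the leading coefficient}\label{secinv}
The leading coefficient in the linearization of \eqref{law2} at time $0$ is $\mathsf M_*:=\mathsf C(0,\bb(0))-D\bb(0)$. We now show that it is invertible.

\begin{theorem}\label{thinv}
For every $\delta\in(0,1)$ and $v\in(0,c_R)$ we have
\[
\mathsf M_*(p_0,p_2)=\kappa(v)\big(m_1p_0\,e_2+m_2p_2\,e_1\big),\qquad m_1>0,\qquad m_2\ge\frac12-\frac1{2\pi}.
\]
\end{theorem}

The sign of $m_1$ expresses the known monotonicity of Freund's universal function of the crack speed \cite{F}. The number $m_2$ is the dynamic counterpart of the factor $\frac12$ of Cotterell and Rice \cite{CR}. The proof relies on the following factorization.

\begin{lemma}\label{lemfac}
For $j=1,2$ we have $Q_j(z)=2(1-\delta)\ell_j(z)\ell_j(-z)$, where $\ell_j$ is holomorphic and has no zeros in $\mathbb C\setminus(-\infty,-c_R]$, and $\ell_j(z)/\sqrt z$ has a positive limit at infinity. Moreover $\ell_j(0)=1$, and $\ell_j,\ell_j'>0$ on $(-c_R,\infty)$.
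\end{lemma}
\begin{proof}
Consider the decaying solution $u=\e^{iy_1}U(y_2)$ of $\div\sigma(u)=-z^2u$ in $\R^2_+$. For $j=1$ prescribe $U_2(0)=1$ and zero shear traction. For $j=2$ prescribe $U_1(0)=1$ and zero normal traction. The remaining traction has amplitude $Q_j(z)$ (compare \eqref{dn} below), and Green's formula gives
\[
Q_j(z)=\int_0^\infty\big(\sigma(u)\cdot\nabla\bar u-z^2|u|^2\big)\de y_2 .
\]
Hence $\Im Q_j<0$ when $\Im z^2>0$. It follows that $\log(Q_j/Q_j(0))$ is a holomorphic function of $z^2\notin[c_R^2,\infty)$, with logarithmic growth and bounded imaginary part. Put $\phi_j(t):=-\arg Q_j(t+i0)\in[0,\pi]$. Cauchy's formula gives the factorization with
\[
\log\ell_j(z)=\frac z\pi\int_{c_R}^\infty\frac{\phi_j(t)}{t(t+z)}\de t,\qquad
\frac{\ell_j'(z)}{\ell_j(z)}=\frac1\pi\int_{c_R}^\infty\frac{\phi_j(t)}{(t+z)^2}\de t.
\]
By \eqref{Q}, $\phi_j=\pi/2$ for $t>\delta^{-1/2}$. All the assertions follow.
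\end{proof}

\begin{proof}[Proof of Theorem \ref{thinv}]
\emph{Step 1: reduction to a half-plane.} By linearity it is enough to compute $\mathsf C(0,e_2)$. The steady solution is then the opening field $u:=S_{A_0}e_2$. Its component $u_1$ is even in $y_2$, and $u_2$ is odd. On $y_2=0^+$ we have \cite[Section 4.3]{F}
\begin{equation}\label{modeI}
u_2=\tfrac12(-y_1)_+^{1/2},\qquad\sigma_{12}(u)=0,\qquad u_1=\sigma_{11}(u)=\sigma_{22}(u)=0\ \text{ for }y_1<0 .
\end{equation}

We use the variation $g(\xi)=\e^\xi p$. It is a sum $\sum_{l\in\mathbb Z}\e^lg_0(\xi-l)$ with $g_0\in C_c^\infty$. The response to $g_0$ is causal and grows polynomially, so the responses can be summed. A solution which decays exponentially as $s\to-\infty$ is unique by the energy estimate. Hence, by translation invariance, the sum has the form $\e^sW(y)$ with $W\in H^1(\Pi)$. Differentiating \eqref{E} and using \eqref{tr}, we find
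\begin{equation}\label{Wexp}
\int_0^{1/4}r^{-5/2}\big|[W](r)-\mathsf C(0,e_2)p\sqrt r\big|^2\de r<\infty .
\end{equation}

Let $\psi:=\chi(y)\e^{y_1}$. The variation at a fixed point $(t,x)$ is $\e^sw$, where
\[
w:=W+vp_0\psi\,\partial_1u-p_2\psi\,\partial_2u\in L^2,\qquad
\div\sigma(w)=v^2(1-\partial_1)^2w\ \text{ in }\R^2_\pm .
\]
In a chart $\Psi$, the conormal flux through $\{y_2=\mathrm{const}\}$ is the contraction of $(-\dot u,\sigma e_1,\sigma e_2)$ with $\partial_s\Psi\times\partial_1\Psi$. With $\sigma=\sigma(u)$ and $\psi_t:=v(1-\partial_1)\psi$, its variation is $v^{-1}\e^sJ$, where
\[
J:=\sigma(w)e_2+p_0\big(\psi_t\sigma e_2-v\psi\,\partial_1\sigma e_2\big)+p_2\big(\psi\,\partial_2\sigma e_2-\partial_1\psi\,\sigma e_1-v\psi_t\partial_1u\big).
\]
The weak formulation says that the distributional limits of $J$ on $y_2=0^\pm$ coincide and are supported in $[0,\infty)$. We also note that $\psi_t=0$ for $y_1\le1$, and that $\partial_2\sigma e_2=v^2\partial_1^2u-\partial_1\sigma e_1$.

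For $\zeta\in i\R$ put $\hat f(\zeta):=\int\e^{-\zeta y_1}f(y_1,0^+)\de y_1$. We call $\hat f$ a \emph{minus} function if the trace is supported in $(-\infty,0]$, and a \emph{plus} function if it is supported in $[0,\infty)$. They extend holomorphically to $\Re\zeta<0$ and $\Re\zeta>0$, respectively. An element of $L^2(i\R)$ of both kinds is zero. With $c_0:=\sqrt\pi/4$ we have
\begin{equation}\label{transf}
\widehat{\psi\partial_1u_2}=-c_0(1-\zeta)^{-1/2},\qquad\widehat{\psi\partial_1^2u_2}=c_0(1-\zeta)^{1/2}.
\end{equation}
By \eqref{Wexp}, if the component $W_j$ is odd in $y_2$, then
\begin{equation}\label{abel}
\big(\mathsf C(0,e_2)p\big)_j=c_0^{-1}\lim_{\zeta\to-\infty}(-\zeta)^{3/2}\hat W_j(\zeta).
\end{equation}

Set $q:=v(1-\zeta)$, $\alpha_1:=\sqrt{\delta q^2-\zeta^2}$, $\alpha_2:=\sqrt{q^2-\zeta^2}$, and $b:=q^2-2\zeta^2$. In $\R_+^2$ the transform of $w$ is a combination of $(\zeta,-\alpha_1)\e^{-\alpha_1y_2}$ and $(\alpha_2,\zeta)\e^{-\alpha_2y_2}$. Their stresses $(\hat\sigma_{12},\hat\sigma_{22})$ on $y_2=0$ are $(-2\zeta\alpha_1,b)$ and $(-b,-2\zeta\alpha_2)$. Eliminating the coefficients, we get
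\begin{equation}\label{dn}
\begin{gathered}
\hat\sigma_{12}(w)=-\Lambda_2\hat w_1-\frac{\zeta(2\alpha_1\alpha_2-b)}{q^2\alpha_2}\hat\sigma_{22}(w),\qquad
\hat\sigma_{22}(w)=-\Lambda_1\hat w_2\ \text{ if }\hat\sigma_{12}(w)=0,\\
\Lambda_j:=\frac{b^2+4\zeta^2\alpha_1\alpha_2}{q^2\alpha_j}=|\zeta|\,Q_j(q/\zeta).
\end{gathered}
\end{equation}
By Lemma \ref{lemfac}, $\Lambda_j=\Lambda_j^-\Lambda_j^+$, where
\[
\Lambda_j^-:=\sqrt{-\zeta}\;\frac{\ell_j(v-v/\zeta)}{\ell_j(v)},\qquad
\Lambda_j^+:=2(1-\delta)\sqrt\zeta\;\ell_j(v)\,\ell_j(v/\zeta-v).
\]
The factor $\Lambda_j^\pm$ is holomorphic in $\pm\Re\zeta>0$, with modulus comparable to $(1+|\zeta|)^{1/2}$. Since $\ell_2\ge1$ on $[0,\infty)$,
\begin{equation}\label{low}
\Lambda_2^+(t)\ge2(1-\delta)\sqrt t\qquad\text{for }0<t<1 .
\end{equation}

\emph{Step 2: variation of the speed.} Let $p=(1,0)$. By reflection symmetry $W_1$ is even, $W_2$ is odd, and $J_1=0$ on $y_2=0$. By \eqref{modeI}, $\hat\sigma_{12}(w)=0$ and $\hat\sigma_{22}(w)$ is a plus function. By \eqref{transf}, $\hat w_2=\hat W_2-vc_0(1-\zeta)^{-1/2}$.

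Since the trace of $W$ is in $H^{1/2}$, the function $\Lambda_1^-\hat w_2+vc_0$ is a minus function in $L^2$. By \eqref{dn} it is also a plus function, so it vanishes. Thus $\hat W_2=vc_0\big((1-\zeta)^{-1/2}-1/\Lambda_1^-\big)$, and \eqref{abel} gives
\[
\mathsf C(0,e_2)p=\Big(-\frac v2+v^2\frac{\ell_1'(v)}{\ell_1(v)}\Big)e_2 .
\]
By \eqref{law2}, $D\bb(0)p=\kappa(v)\big(-\frac v2+\frac{v^2}2Q_1'(v)/Q_1(v)\big)e_2$. Hence
\[
m_1=\frac{v^2}2\Big(\frac{\ell_1'(v)}{\ell_1(v)}+\frac{\ell_1'(-v)}{\ell_1(-v)}\Big)>0 .
\]

\emph{Step 3: variation of the direction.} Let $p=(0,1)$. Now $W_1$ is odd, $W_2$ is even, and $J_2=0$ on $y_2=0$. On that line $\partial_2u_1=-\partial_1u_2$. By \eqref{modeI} and \eqref{transf}, $\hat\sigma_{12}(w)$ is a plus function and
\[
\hat w_1=\hat W_1-c_0(1-\zeta)^{-1/2},\qquad\hat\sigma_{22}(w)=-v^2c_0(1-\zeta)^{1/2}.
\]
Therefore \eqref{dn} becomes
\begin{equation}\label{WH}
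\Lambda_2^-\hat W_1+\frac{\hat\sigma_{12}(w)}{\Lambda_2^+}=c_0E,\qquad
E:=\frac{b(b-vq\zeta)+2\zeta\alpha_1\alpha_2(2\zeta+vq)}{q^2\alpha_2\,(1-\zeta)^{1/2}\Lambda_2^+}.
\end{equation}
In the right half-plane, $\alpha_1$ and $\alpha_2$ branch at $t_1:=v\sqrt\delta/(1+v\sqrt\delta)$ and $t_2:=v/(1+v)$. Just above the corresponding cuts $\alpha_j=-i|\alpha_j|$. Across $(1,\infty)$ all three square roots change sign, so $E$ is holomorphic in the right half-plane outside $[t_1,1]$. With $x:=t/(v(1-t))$ we compute
\[
\Im E(t+i0)=-\frac{t\,H(x)}{\sqrt{1-t}\,\Lambda_2^+(t)},\qquad
H(x):=2(2x+v)\sqrt{x^2-\delta}-\frac{(2x^2-1)(2x^2-1+vx)}{x\sqrt{x^2-1}}\,1_{\{x>1\}}.
\]
The points $t_1,t_2,1$ correspond to $x=\sqrt\delta,1,\infty$. The numerator of $E$ vanishes to second order at $\zeta=1$. Thus $E$ has at most inverse square root singularities, and it is bounded at infinity. Consequently, if
\[
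E_-(\zeta):=\frac1\pi\int_{t_1}^1\frac{\Im E(t+i0)}{t-\zeta}\de t,
\]
then $E-E_-$ is a bounded plus function, while $E_-$ is a minus function in $L^2$. From \eqref{WH} we get $\Lambda_2^-\hat W_1=c_0E_-$. Since $D\bb(0)p=-\kappa(v)e_1$, formula \eqref{abel} gives
\begin{equation}\label{m2}
m_2=1-\frac1\pi\int_{t_1}^1\frac{t\,H(x)}{\sqrt{1-t}\,\Lambda_2^+(t)}\de t .
\end{equation}

For $x>1$ we use $2x\sqrt{x^2-1}\le2x^2-1$, $2x\sqrt{x^2-\delta}\le2x^2-\delta$, and $\sqrt{x^2-\delta}\le x$ to obtain
\[
H(x)\le2(2x^2-\delta)+2vx-2(2x^2-1+vx)=2(1-\delta).
\]
By \eqref{low}, the integral over $(t_2,1)$ is at most $\int_0^1\sqrt{t/(1-t)}\de t=\pi/2$. On $(t_1,t_2)$ we use \eqref{low} again, together with $t/(1-t)=vx$ and $\mathrm dt=v(1+vx)^{-2}\mathrm dx$. The integral there is at most
\[
\frac1{1-\delta}\int_{\sqrt\delta}^1\sqrt{vx}\;\frac{v(2x+v)}{(1+vx)^2}\sqrt{x^2-\delta}\de x\le\frac1{1-\delta}\int_{\sqrt\delta}^1x\de x=\frac12 .
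\]
Inserting these two bounds in \eqref{m2} gives $m_2\ge\frac12-\frac1{2\pi}$.
\end{proof}

\section{Existence and uniqueness for the coupled problem}\label{secex}
For $h\in\mathcal H$ we define, on $[-1,1]$,
\[
\mathcal G[h]:=\kk[h]-\bb(\bar\gamma'+h'),\qquad
\mathsf M[h]:=\mathsf C(\bar\gamma'+h',\kk[h])-D\bb(\bar\gamma'+h').
\]
We have to solve $\mathcal G[h]=0$. For $s\le0$ this holds by causality and by the assumption on the history. By Lemmas \ref{lemref} and \ref{lemdep} we may suppose that $\mathsf M[h]$ is uniformly close to $\mathsf M_*$. It then has a bounded inverse, by Theorem \ref{thinv}. We set
\[
\mathcal N[h](s):=h'(s)-\int_0^s\mathsf M[h]^{-1}\,\mathcal G[h]' .
\]
This function is smooth and vanishes for $s\le0$. For $0<S\le1$,
\begin{equation}\label{equiv}
\mathcal G[h]=0\ \text{ on }[0,S]\qquad\Longleftrightarrow\qquad h'=\mathcal N[h]\ \text{ on }[0,S].
\end{equation}
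The next lemma shows that $\mathcal N$ has order less than one.

\begin{lemma}\label{lemN}
\emph{(i)} For $h_1,h_2\in\mathcal H$ and $0<S\le1$,
\[
\|\mathcal N[h_1]-\mathcal N[h_2]\|_{C^0([0,S])}\le C\|h_1-h_2\|_{C^{19/20}([0,S])}.
\]
\emph{(ii)} Let $\alpha\ge m+1$ and $h\in\mathcal H$, with $\|h\|_{C^m}\le\eps_1/2$ and $\|h\|_{C^\alpha}\le L$. Then
\[
\|\mathcal N[h]\|_{C^{\alpha-1+1/40}([-1,1])}\le C(\alpha,L).
\]
\end{lemma}
\begin{proof}
(i) Let $g$ vanish on $(-\infty,0]$. By Theorem \ref{thlin}, the derivative of $\mathcal G$ at $h$ in the direction $g$ is $\mathsf Mg'+\mathcal R_hg$, which vanishes at $s=0$. After an integration by parts the term $g'(s)$ cancels, and the derivative of $\mathcal N$ is
\[
-\mathsf M^{-1}\mathcal R_hg+\int_0^s(\mathsf M^{-1})'(\mathsf Mg'+\mathcal R_hg)-\int_0^s\big(D_h(\mathsf M^{-1})g\big)\mathcal G' .
\]
Both integrands are linear combinations of $g'$ and $\mathcal R_hg$, with coefficients bounded in $C^1$. Integrating the terms with $g'$ by parts, we bound the whole expression by $C\|g\|_{C^{19/20}}$. By causality we may modify $g$ after $S$, so only its norm on $[0,S]$ matters. Now integrate along the segment from $h_1$ to $h_2$.

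(ii) Let $h_\lambda$ be the mollification of $h$ at scale $1/\lambda$, with a kernel supported in $(0,1)$ whose moments of orders $1,\dots,\lceil\alpha\rceil$ vanish. For $\lambda\ge\lambda_0(\alpha,L)$ we have $h_\lambda\in\mathcal H$ and
\[
\|h-h_\lambda\|_{C^{19/20}}\le C\lambda^{-\beta},\qquad\|h_\lambda\|_{C^{m+j}}\le C_j\lambda^j,\qquad\beta:=\alpha-\tfrac{19}{20}.
\]
By (i) and Lemma \ref{lemdep}(i),
\[
\|\mathcal N[h]-\mathcal N[h_\lambda]\|_{C^0}\le C\lambda^{-\beta},\qquad\|\mathcal N[h_\lambda]\|_{C^j}\le C_j\lambda^j\quad\text{for every }j.
\]
Let $\beta':=\beta-\frac1{40}=\alpha-1+\frac1{40}$. By interpolation,
\[
\|\mathcal N[h_{2\lambda}]-\mathcal N[h_\lambda]\|_{C^{\beta'}}\le C_j\lambda^{\beta'-\beta(1-\beta'/j)}.
\]
The exponent is negative for $j$ large. We conclude by summing over $\lambda=2^l\lambda_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Step 1: the crack.} Let $S\le\frac12$. Define $h_0:=0$ and
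\[
h_{l+1}(s):=\int_0^s\vartheta(\xi/S)\,\mathcal N[h_l](\xi)\de\xi,
\]
where the integrand is extended by zero outside $[0,2S]$. Suppose that $\|h_l\|_{C^{m+1}}\le\eps_1/2$. By Lemma \ref{lemN}(ii), $\mathcal N[h_l]$ is bounded in $C^{m+1/40}$. Since it vanishes for $s\le0$, we get $\|h_{l+1}\|_{C^{m+1}}\le CS^{1/40}$. For $S$ small this is at most $\eps_1/2$, so the sequence is well defined. By Lemma \ref{lemN}(i),
\[
\|h_{l+1}'-h_l'\|_\infty\le CS^{1/20}\|h_l'-h_{l-1}'\|_\infty .
\]
For $S$ small, $h_l$ therefore converges in $C^1$ to a function $h$.

By Lemma \ref{lemN}(ii), a bound for the sequence in $C^\alpha$ implies a bound in $C^{\alpha+1/40}$. Hence the sequence is bounded in every $C^\alpha$, and $h\in\mathcal H$. Passing to the limit and using \eqref{equiv}, we get $\mathcal G[h]=0$ on $[0,S]$. Thus $\bar\gamma+h$ defines a smooth extension of $X$, which is a tip motion for a short time. Near the origin $u_h$ is a regular solution which extends the history and satisfies \eqref{law}.

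\emph{Step 2: the displacement in $\Omega$.} By (E) and (D), the standard theory on a fixed domain extends the history to a weak solution $u^\sharp$ on $\Omega\setminus\Gamma_0$ for $t>0$. Consider a point near the origin with $t>0$ and $|x|>c't$, where $c'$ is large. Its backward cone does not meet the new part of the crack, so $u_h=u^\sharp$ there by Lemma \ref{lemhyp}(ii). For $T$ small we can therefore set $u:=u_h$ in a small disc and $u:=u^\sharp$ outside it. This is the required Griffith evolution.

\emph{Step 3: uniqueness.} Consider two extensions. We may take as time $0$ the last time up to which they agree, so it is enough to show that they agree for a further short time. Near $\xi=0$ their cracks are $\bar\gamma+h^1$ and $\bar\gamma+h^2$, where $h^i$ is smooth and vanishes for $\xi\le0$. After a cutoff at a small scale we have $h^i\in\mathcal H$. By Lemma \ref{lemhyp}(ii), the displacements coincide with $u_{h^i}$ near the origin. By \eqref{equiv} and Lemma \ref{lemN}(i), for all small $S$,
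\[
\|(h^1-h^2)'\|_{C^0([0,S])}\le CS^{1/20}\|(h^1-h^2)'\|_{C^0([0,S])}.
\]
Hence the cracks coincide for a short time, and so do the displacements near the tip. The difference of the displacements then solves the homogeneous problem on the fixed domain $\Omega\setminus\Gamma_0$ with zero initial data, so it vanishes.
\end{proof}

\end{document}
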